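# Multiplicative chaos for the classical compact groups, up to and including the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that powers of the characteristic polynomial of a Haar orthogonal, symplectic or unitary matrix converge to Gaussian multiplicative chaos on the whole circle, throughout the subcritical phase and at criticality. Arbitrary combinations of modulus and argument are allowed, subject only to integrability. The same holds for the Jacobi and circular β-ensembles for every β > 0.

## 1. Results

Let $P_N(z)=\prod_{j=1}^N(1-ze^{-i\theta_j})$, where the points $e^{i\theta_j}$ have one of the following laws.

* The eigenvalues of a Haar matrix in $U(N)$, $O(N)$, $SO(N)$, $O(N)\setminus SO(N)$ or $Sp(N)$ ($N$ even). Here we put $\beta=2$.
* The circular ensemble CβE, with density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$.
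* The Jacobi ensemble. There are $N/2$ conjugate pairs, and the points $x_j=2\cos\theta_j$ have density proportional to $\prod_{j<k}|x_j-x_k|^\beta\prod_j(2-x_j)^a(2+x_j)^b$, with fixed $a,b>-1$.

We identify $\mathbb C$ with $\mathbb R^2$ and write $w\cdot\zeta=\operatorname{Re}(\bar w\zeta)$. Let $\log P_N$ be the sum of the principal logarithms of the factors. For $w\in\mathbb C$ define
$$\mu_N(d\theta)=\frac{e^{w\cdot\log P_N(e^{i\theta})}}{E\,e^{w\cdot\log P_N(e^{i\theta})}}\,d\theta,\qquad e^{w\cdot\log P_N}=|P_N|^{\operatorname{Re}w}e^{\operatorname{Im}w\,\operatorname{Im}\log P_N}.$$

For $w\ne0$ put
$$\gamma=\frac{|w|}{\sqrt\beta},\qquad G(z)=\sqrt{\frac2\beta}\sum_{k\ge1}\frac{\mathcal N_kz^k}{\sqrt k},\qquad X(\theta)=\frac{w\cdot G(e^{i\theta})}{\gamma}.$$
The $\mathcal N_k$ are independent standard Gaussians, complex for $U(N)$ and CβE and real otherwise. On each open half-circle, $X$ has covariance $-\log|\theta-\theta'|$ plus a smooth function. Let $M_\gamma$ ($\gamma<\sqrt2$) be its multiplicative chaos and $M'$ its critical (derivative) chaos. Both are defined on the two half-circles and give no mass to $\pm1$.

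**Theorem.** *Let $\operatorname{Re}w>-1$. For each of the ensembles above, the following limits hold in law, for the weak topology of finite measures on the whole circle.*

*(a) If $0<|w|^2<2\beta$, then $\mu_N\to M_\gamma$.*

*(b) If $|w|^2=2\beta$, then $M'$ has finite total mass almost surely, and*
$$\sqrt{\log N}\,\mu_N\to\sqrt{2/\pi}\;M'.$$

This is the whole natural range. For $\operatorname{Re}w\le-1$ the power of $P_N$ is not integrable, and for $|w|^2>2\beta$ the chaos is supercritical.

### Previous results and what is new

*Orthogonal and symplectic groups.* The best result I know is that of Forkel and Keating [FK]; our $w$ is twice the sum of their two parameters. They prove (a) on the whole circle when $|w|^2<2$ and $0\le\operatorname{Re}w<1$. They prove it away from $\pm1$ when $|w|^2<2$ and $\operatorname{Re}w>-1/2$. The Theorem covers $|w|^2\le4$, $\operatorname{Re}w>-1$, on the whole circle.

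*Circular ensembles.* Subcritical convergence for $U(N)$ is due to Webb [W] and Nikula, Saksman and Webb [NSW]. Lambert and Najnudel [LN] prove (a) for every CβE, for real or purely imaginary $w$. At criticality, Paquette and Zeitouni [PZ] constructed a derivative martingale from the modulus or argument of the auxiliary polynomials $\Phi_n^*$ of Section 2. Lambert, Najnudel, Paquette and Zeitouni [LNPZ] have just identified its limit with critical chaos.

*Other ensembles.* There are subcritical results for Hermitian ensembles with $\beta\in\{1,2,4\}$, for example [BWW, Kiv]. A critical result for complex i.i.d. matrices is given in the preprint [CFG].

To my knowledge, the following are new:

1. the full subcritical phase for the orthogonal and symplectic groups, and for Jacobi ensembles with general $\beta$;
2. the critical case for all these ensembles, including control at $\pm1$;
3. the critical limit (b) for the characteristic polynomial itself of $U(N)$ and CβE, for all admissible complex $w$.

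The proof does not use the results of [FK], [LN], [PZ] or [LNPZ].

### Method and credit

The main device is a concentration estimate, Proposition 9. It follows from Bessel's inequality and needs no two-point asymptotics. The singularity of the covariance on the antidiagonal therefore plays no role.

Several ideas are borrowed. Summation by parts for Jacobi phases appears in [Kil], and freezing phases on short blocks in [CMN]. Identifying the limit from inside the disc comes from [CN, LN], and the Fourier expansion of the last factor from [LN]. Barriers and martingale brackets at criticality are used in [DRSV, La]. Lemma 4 is a Wegner-type estimate, and Lemma 6 uses Johansson's loop equation method [J].

## 2. The model and the quoted results

Given $\alpha_0,\alpha_1,\dots$ in the open unit disc, set $\Phi_0=\Phi_0^*=1$ and
$$\Phi_{k+1}=z\Phi_k-\bar\alpha_k\Phi_k^*,\qquad \Phi^*_{k+1}=\Phi_k^*-\alpha_kz\Phi_k.$$
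On the closed disc put $\varphi_k=\log\Phi_k^*$ and $B_k=z\Phi_k/\Phi_k^*$. Then $|B_k(z)|\le|z|$ and
$$\varphi_{k+1}=\varphi_k+\log(1-\alpha_kB_k),\qquad B_{k+1}=z\frac{B_k-\bar\alpha_k}{1-\alpha_kB_k},\tag{1}$$
$$B_k(e^{i\theta})=\exp\big(i(k+1)\theta-2i\operatorname{Im}\varphi_k(e^{i\theta})\big).\tag{2}$$

We take the $\alpha_k$ independent, in one of two ways.

* **Circular model.** $\alpha_k$ is rotation invariant and $|\alpha_k|^2\sim\mathrm{Beta}(1,\beta(k+1)/2)$.
* **Real model.** $\alpha_k\in(-1,1)$ has density proportional to $(1-x)^{a_k-1}(1+x)^{b_k-1}$, where
$$(a_k,b_k)=\begin{cases}(\frac{\beta k}4+a+1,\ \frac{\beta k}4+b+1),&k\text{ even},\\[2pt](\frac{\beta(k-1)}4+a+b+2,\ \frac{\beta(k+1)}4),&k\text{ odd}.\end{cases}$$

Let $\mathcal F_k=\sigma(\alpha_0,\dots,\alpha_{k-1})$ and $E_k=E[\,\cdot\mid\mathcal F_k]$. A *phase at time $n$* is a unimodular random variable $u$ independent of $\mathcal F_n$. In the circular model it is required to be uniform.

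**Matrix models** ([KN, Theorems 1 and 2], [KK, Section 4], with the coefficients reversed as in [KN, Proposition B.2]). We have
$$P_{n+1}\overset{d}=\Phi_n^*\,(1-uB_n)\tag{3}$$
in the following cases:

* CβE: the circular model.
* Jacobi: the real model, with $n$ odd and $u=-1$.
* $O(n+1)$: the real model with $\beta=2$, $a=b=-\frac12$, and $u$ a fair sign.

By Weyl's formula, $U(N)$ is the case $\beta=2$ of CβE. The group $Sp(N)$ and the two components of $O(N)$ are Jacobi ensembles with $\beta=2$ and $a,b\in\{\pm\frac12\}$, up to deterministic eigenvalues $\pm1$, which cancel in $\mu_N$. So it suffices to treat (3) with an arbitrary phase. In this coupling we prove convergence in probability.

**Gaussian chaos.** Let $g$ be continuous, with support avoiding $\pm1$. The following facts hold for fields with covariance $-\log|\theta-\theta'|$ plus a smooth function.

* **(G1)** [Be, Sh]. For $\gamma<\sqrt2$, the approximations of $M_\gamma(g)$ by mollification and by truncation of the Gaussian series converge in $L^1$ to the same limit.
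* **(G2)** [Po, Section 3], [La]. As $\gamma\uparrow\sqrt2$, $M_\gamma(g)/(\sqrt2-\gamma)\to2M'(g)$ in probability.

Fact (G1) extends to the approximation by $G(re^{i\theta})$, $r\uparrow1$. Indeed, this approximation is the conditional expectation, given $(\mathcal N_k)$, of the chaos built from $r^k\mathcal N_k+\sqrt{1-r^{2k}}\mathcal N'_k$, where $(\mathcal N'_k)$ is an independent copy. Hence its truncation error in $L^1$ is small uniformly in $r$.

**Conventions.** Put $s=s(\theta)=|\sin\theta|$, and assume $s>0$. When no argument is shown, $\varphi_k$ and $B_k$ are evaluated at $e^{i\theta}$. Constants may depend on $\beta,a,b,w$ and other fixed parameters, but not on $\theta$ or the indices. The dot product is extended bilinearly to $\mathbb C^2$.

The Beta integral gives, for fixed $r,q\ge0$ and large $k$,
$$E\alpha_k=\frac{c+(-1)^kc'}k+O(k^{-2}),\quad E|\alpha_k|^2=\frac2{\beta k}+O(k^{-2}),\quad E\frac{|\alpha_k|^r}{(1-|\alpha_k|)^q}\lesssim k^{-r/2}.\tag{4}$$

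## 3. One-point estimates

**Lemma 1.** *Let $\lambda$ range over a bounded subset of $\mathbb C^2$, and let $p\in[0,1]$. Put*
$$Y_{l,n}=e^{\lambda\cdot(\varphi_n-\varphi_l)}\prod_{k=l}^{n-1}(1-|\alpha_k|^2)^p,\qquad\kappa(\lambda)=\frac{\lambda\cdot\lambda}{2\beta}-\frac{2p}\beta .$$
*There are constants $C_0,k_0$ such that the following hold.*

*(i) If $n\ge l\ge C_0s^{-2}$, then $E_lY_{l,n}=(n/l)^{\kappa(\lambda)}+O\big((n/l)^{\kappa(\operatorname{Re}\lambda)}\,l^{-1/2}/s\big)$.*

*(ii) If $\lambda\in\mathbb R^2$ and $n\ge l\ge k_0$, then $s^C\lesssim(n/l)^{-\kappa(\lambda)}E_lY_{l,n}\lesssim s^{-C}$. If also $n\le3l$, then $E_lY_{l,n}\lesssim1$.*

*Proof.* Let $Z_k=Y_{k,k+1}$. Taylor's formula and (4) give
$$E_kZ_k=1+\frac{\kappa(\lambda)}k+\frac1k\sum_{\sigma,q}c_{\sigma,q}\,\sigma^kB_k^q+O(k^{-3/2}),\tag{5}$$
with bounded constants $c_{\sigma,q}$. Here $(\sigma,q)$ runs over the four pairs $(\pm1,\pm1)$ and the two pairs $(1,\pm2)$. In the circular model all $c_{\sigma,q}$ vanish. In the real model the terms of orders one and two are
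$$-E\alpha_k\,(\lambda\cdot B_k)+E\alpha_k^2\big(\tfrac12(\lambda\cdot B_k)^2-\tfrac12\lambda\cdot B_k^2-p\big),$$
and $(\lambda\cdot B_k)^2$ equals $\frac12\lambda\cdot\lambda$ plus a combination of $B_k^{\pm2}$.

Define the corrector
$$y_k=\frac1k\sum_{\sigma,q}\frac{c_{\sigma,q}\,\sigma^kB_k^q}{1-\sigma e^{iq\theta}}.$$
The denominators have modulus at least $s$, so $|y_k|\lesssim1/(ks)$. Since $B_{k+1}=e^{i\theta}B_k+O(|\alpha_k|)$, the difference $y_k-y_{k+1}$ equals the oscillating term in (5) up to $O((|\alpha_k|+1/k)/(ks))$. Hence
$$E_k[Z_k(1+y_{k+1})]=(1+1/k)^{\kappa(\lambda)}(1+y_k)+O(k^{-3/2}/s).\tag{6}$$

For real $\lambda$ and $k\ge C_0s^{-2}$, the corrector is real and $|y_k|\le\frac12$. Iterating (6) gives (i). For complex $\lambda$, multiply (6) by $(n/(k+1))^{\kappa(\lambda)}Y_{l,k}$, apply $E_l$ and sum over $k$. The errors are bounded by the real case, because $\operatorname{Re}\kappa(\lambda)\le\kappa(\operatorname{Re}\lambda)$.

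For (ii), use $E_kZ_k=1+O(1/k)$ up to time $C_0s^{-2}$ and (i) afterwards. When $n\le3l$, use the former bound throughout. ∎

**Lemma 2.** *For $\operatorname{Re}w>-1$, the limit $c_w(\theta)=\lim_kk^{-\gamma^2/2}Ee^{w\cdot\varphi_k}$ exists and is jointly continuous in $(w,\theta)$ where $s>0$. Locally uniformly in $w$, both $c_w(\theta)$ and $k^{-\gamma^2/2}Ee^{w\cdot\varphi_k}$ lie between $cs^C$ and $Cs^{-C}$.*

*Proof.* Fix $k$ and $p\in(0,1)$. We first show that $E|\Phi_k^*|^{-p}\lesssim s^{-C}$.

In the circular model this follows from rotation invariance, one factor at a time. In the real model choose an odd $n\ge k$ and take $u=-1$ in (3). Then
$$2^{n+1}|\Phi_k^*|\ge|P_{n+1}(e^{i\theta})|=\prod_j|2\cos\theta-x_j|.$$
Bound the Vandermonde factor in the Jacobi density by a constant, and use
$$\int_{-2}^2|2\cos\theta-x|^{-p}(2-x)^a(2+x)^b\,dx\lesssim s^{-C}.$$

Since $|\Phi_k^*|\le2^k$ and $|\operatorname{Im}\varphi_k|\le k\pi/2$, we get $Ee^{w\cdot\varphi_k}\lesssim s^{-C}$ for fixed $k$. Applied to $-\varepsilon w$, this bound and Jensen's inequality give the lower bound. Applied to $(1+\varepsilon)w$, it gives uniform integrability, hence continuity. Lemma 1 extends the bounds to all $k$ and gives locally uniform convergence. ∎

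From now on $\operatorname{Re}w>-1$. Put
$$W_k(\theta)=W_k^w(\theta)=\frac{e^{w\cdot\varphi_k}}{c_w(\theta)k^{\gamma^2/2}},\qquad\Theta_k=\{\theta:s\ge k^{-1/6}\}.$$
By Lemma 1 there is $k_1$ such that, for $n\ge k\ge k_1$ and $\theta\in\Theta_k$,
$$E_kW_n=W_k(1+O(k^{-1/3})),\qquad EW_k=1+O(k^{-1/3}),\tag{7}$$
with both error terms at most $\frac12$.

**Lemma 3 (stability).** *Let $|z'|\le1$ and $h=|z'-e^{i\theta}|$. Put $\Delta_k=\varphi_k(z')-\varphi_k$ and $D_k=|B_k(z')-B_k|$. There is $c>0$ such that, for $n\ge k_0$,*
$$E\big[W_n\min(1,|\Delta_n|+D_n)\big]\lesssim s^{-C}(nh)^c.$$

*Proof.* Choose $p\in(0,1)$ with $\operatorname{Re}w-2p>-1$. Put
$$\Pi_{i,k}=\prod_{l=i}^{k-1}\frac{1-|\alpha_l|^2}{|1-\alpha_lB_l|^2},\qquad\Psi_k=\sum_{i=0}^k\Pi_{i,k},\qquad\tau=\min\{k:|\Delta_k|>1\}.$$
By (1), $D_0=h$ and
$$D_{k+1}\le h+\frac{(1-|\alpha_k|^2)D_k}{|1-\alpha_kB_k|\,|1-\alpha_kB_k(z')|}.$$
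Thus for $k<\tau$,
$$D_k\le\min(2,e^2h\Psi_k)\lesssim(h\Psi_k)^p.\tag{8}$$

We claim that, for $k\ge k_0$,
$$E[W_k\Psi_k^p]\lesssim s^{-C}k^p.\tag{9}$$
Lemma 1(ii) with $\lambda=w-2p$ gives, for $k\ge l\ge k_0$,
$$E_l[W_k\Pi_{l,k}^p]\lesssim s^{-C}W_l\,(k/l)^{2p(p-1-\operatorname{Re}w)/\beta}\le s^{-C}W_l.$$
Split the sum $\Psi_k$ into the group $i\le k_0$ and dyadic groups $l<i\le l'=\min(2l,k)$, and use subadditivity of $x^p$.

The first group equals $\Psi_{k_0}\Pi_{k_0,k}$, and $\Psi_{k_0}\lesssim|\Phi_{k_0}^*|^{-2}$. By Lemma 2 it contributes $O(s^{-C})$. A dyadic group equals $\Pi_{l',k}\sum_i\Pi_{i,l'}$. By Hölder's inequality and Lemma 1(ii), it contributes at most
$$Cs^{-C}(EW_{l'})^{1-p}\Big(\sum_iE[W_{l'}\Pi_{i,l'}]\Big)^p\lesssim s^{-C}l^p.$$
Summing proves (9).

Let $Q$ be the probability measure with density $W_n/EW_n$, and let $V_k=E_kW_n/W_k$ for $k_0\le k\le n$. Lemma 1 gives $s^C\lesssim V_k\lesssim s^{-C}$ and $V_k=1+O(s^{-C}k^{-1/2})$.

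Given $\mathcal F_k$, the density of the $Q$-law of $\alpha_k$ with respect to its original law is $W_{k+1}V_{k+1}/(W_kV_k)$. This differs from $1$ by $O(s^{-C}k^{-1/2})$ in conditional $L^2$. Also,
$$\Delta_{k+1}-\Delta_k=-\alpha_k(B_k(z')-B_k)+O\big(|\alpha_k|^2D_k/(1-|\alpha_k|)\big).$$
So under $Q$, the conditional mean and second moment of this increment are both $O(s^{-C}D_k/k)$.

The function $f(\Delta)=|\Delta|^2/(1+|\Delta|^2)$ has bounded first and second derivatives. For $k\le k_0$ we have $f(\Delta_k)\lesssim(h/|\Phi_{k_0}^*|)^p$, because these $\Phi_k^*$ have bounded coefficients. Taylor's formula, Lemma 2, (8) and (9) now give
$$E_Qf(\Delta_{n\wedge\tau})\lesssim s^{-C}\Big(h^p+\sum_{k_0\le k<n}\frac{(hk)^p}k\Big)\lesssim s^{-C}(nh)^p.$$
The same bound follows for $Q(\tau\le n)$, and (8) and (9) give it for $E_Q[D_n;\tau>n]$. The Cauchy–Schwarz inequality finishes the proof, with $c=p/2$. ∎

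The next lemma allows negative powers in the real model, where $u$ provides no averaging.

**Lemma 4.** *Fix $p>1$. Let $n$ be large, $l=\lfloor n/2\rfloor$, and $u$ a phase at time $n$. For every $F\in L^p$ of the circle,*
$$E_l\big[W_n|F(uB_n)|\big]\lesssim W_l\|F\|_p\qquad\text{if }s\ge n^{-1/2}.$$
*For all $s>0$, the same bound holds with an extra factor $s^{-C}$.*

*Proof.* By Lemma 1(ii), every fixed conditional moment of $W_n/W_l$ is bounded for large $n$. By Hölder's inequality it therefore suffices to prove the corresponding bounds for $E_l|F(uB_n)|$, for every $p>1$. This is immediate in the circular model. In the real model we condition on $u$ and absorb it into $F$.

Write $\alpha_k=\tanh v_k$ and $B_k=e^{i\psi_k}$. Let $\Upsilon_v$ be the time-$v$ flow of $\dot\psi=2\sin\psi$ on $\mathbb R$. Then (1) reads $\psi_{k+1}=\theta+\Upsilon_{v_k}(\psi_k)$, and
$$\partial_\psi\Upsilon_v=r(v,\psi):=(\cosh2v-\sinh2v\cos\psi)^{-1},\qquad\partial_v\Upsilon_v=2\sin\psi\;r(v,\psi).$$
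For $\tau\in[0,1]$, define a perturbed chain by $\psi_l^\tau=\psi_l$ and
$$v_k^\tau=v_k+\frac\tau n\sin\psi_k^\tau,\qquad\psi^\tau_{k+1}=\theta+\Upsilon_{v_k^\tau}(\psi_k^\tau).$$
All moments below are conditional on $\mathcal F_l$, and the bounds are uniform in $\tau$.

*Change of variables.* The map $(v_k)\mapsto(v_k^\tau)$ is a triangular bijection with Jacobian one. Let $\varrho_k$ be the density of $v_k$. Then
$$E_l|F(B_n)|=E_l\big[|F(e^{i\psi_n^\tau})|L^\tau\big],\qquad L^\tau=\prod_{k=l}^{n-1}\frac{\varrho_k(v_k^\tau)}{\varrho_k(v_k)}.$$
The function $\log\varrho_k$ is concave, and its derivative at $v_k$ is $-(a_k+b_k)(\alpha_k-E\alpha_k)$. So each factor of $L^\tau$ is at most the exponential of a bounded, conditionally centred variable of variance $O(1/n)$. All positive moments of $L^\tau$ are therefore bounded.

*Monotonicity.* Differentiating the recursion gives
$$y^\tau:=\partial_\tau\psi_n^\tau=\frac2n\sum_{k=l}^{n-1}\pi_k\sin^2\psi_k^\tau,\qquad\pi_k=r_k\prod_{i=k+1}^{n-1}r_i\Big(1+\frac\tau n\sin2\psi_i^\tau\Big),$$
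where $r_k=r(v_k^\tau,\psi_k^\tau)$. By (4), $E_kr_k^q=1+O(1/n)$ for each fixed real $q$. Thus $E_l\pi_k^q\lesssim1$ and $E_ly^\tau\lesssim1$.

*Negative moments of $y^\tau$.* If $s\ge n^{-1/2}$, choose an integer $1\le d\le2/s$ with $|\sin d\theta|\ge\frac12$. Otherwise take $d=1$. Since $|\Upsilon_v(\psi)-\psi|\le(e^{2|v|}-1)|\sin\psi|$,
$$|\sin d\theta|\le|\sin\psi_k^\tau|+|\sin\psi_{k+d}^\tau|+\sum_{i=k}^{k+d-1}(e^{2|v_i^\tau|}-1)|\sin\psi_i^\tau|.$$
Summing over $l\le k<n-d$ gives
$$\frac n4|\sin d\theta|\le\sum_{k=l}^{n-1}f_k|\sin\psi_k^\tau|,\qquad f_k=2+d(e^{2|v_k^\tau|}-1).$$
The $f_k$ have bounded moments, since $d\le2\sqrt n$. By Cauchy–Schwarz,
$$\frac{\sin^2d\theta}{y^\tau}\le\frac8n\sum_{k=l}^{n-1}\frac{f_k^2}{\pi_k},$$
and the right side has bounded moments.

*Conclusion.* Changing variables from $\tau$ to $\psi_n^\tau$ gives
$$E_l\int_0^1|F(e^{i\psi_n^\tau})|^py^\tau d\tau\lesssim\|F\|_p^p\big(1+E_l[\psi_n^1-\psi_n^0]\big)\lesssim\|F\|_p^p.$$
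Now integrate the formula for $E_l|F(B_n)|$ over $\tau$. Apply Hölder's inequality to the two factors $|F|(y^\tau)^{1/p}$ and $L^\tau(y^\tau)^{-1/p}$. ∎

For $\rho\in[0,1]$ let $F_\rho(B)=e^{w\cdot\log(1-\rho B)}$, and let $H(\rho)\ge1$ be its mean over the unit circle. Fix $p_0>1$ with $p_0\operatorname{Re}w>-1$. Since $|1-\rho B|\ge\frac12|1-B|$, dominated convergence shows that the family $(F_\rho)$ is compact in $L^{p_0}$.

**Lemma 5.** *As $n\to\infty$, uniformly in $\rho$, the phase $u$, $k_1\le m\le\sqrt n$ and $\theta\in\Theta_m$,*
$$E_m[W_nF_\rho(uB_n)]=H(\rho)W_m\big(1+O(m^{-1/3})+o(1)\big).$$
*In particular, $E[W_nF_\rho(uB_n)]=H(\rho)+o(1)$ uniformly on $\Theta_{\lfloor\sqrt n\rfloor}$. For all $\theta$, this expectation is $O(s^{-C})$.*

*Proof.* The Fejér means of $F_\rho$ converge in $L^{p_0}$, uniformly in $\rho$. By Lemma 4 and (7), it suffices to treat each Fourier mode $B_n^q$. The mode $q=0$ is (7).

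For $q\ne0$, use (2) and Lemma 1(i) with $\lambda=(\operatorname{Re}w,\operatorname{Im}w-2iq)$. This gives
$$|E_l[W_nB_n^q]|\lesssim_qW_l\big((l/n)^{2q^2/\beta}+l^{-1/3}\big).$$
Take $l=\lfloor\sqrt n\rfloor$. The last assertion follows from Lemmas 2 and 4. ∎

## 4. Identification of the subcritical limit

**Lemma 6.** *The functions $\varphi_k$ converge in probability, locally uniformly in the open disc, to a Gaussian function $\varphi_\infty$. The centred function $\varphi_\infty-E\varphi_\infty$ has the law of $G$. For fixed $n$ and $|z|<1$,*
$$\varphi_\infty(z)=\varphi_n(z)+\log(1-\eta B_n(z))+\Xi,\tag{10}$$
*where $(\Xi,\eta)$ is independent of $\mathcal F_n$ and $|\eta|\le1$. In the circular model, $\eta$ is rotation invariant given $\Xi$.*

*Proof. Convergence.* For $|z|\le r<1$ we have $|B_{k+1}(z)|\le r(|B_k(z)|+|\alpha_k|)$. Hence $\|B_k(z)\|_{L^2}\lesssim_rk^{-1/2}$. The increment in (1) is the sum of the martingale difference $-(\alpha_k-E\alpha_k)B_k(z)$, of variance $O(k^{-2})$, and a term of $L^1$ norm $O(k^{-3/2})$. So $\varphi_k(z)$ converges in $L^1$, uniformly for $|z|\le r$. Cauchy's formula gives locally uniform convergence. The logarithm of the right side of (3) has the same limit.

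*The decomposition.* Restart (1) at time $n$ from any value $B$ with $|B|\le1$. The recursion for $(\Phi_k,\Phi_k^*)$ is linear, so $\prod_{k=n}^{n'}(1-\alpha_kB_k(z))$ is an affine function of $B$. It does not vanish on the closed disc. Its logarithm is therefore $\Xi_{n'}+\log(1-\eta_{n'}B)$, with $|\eta_{n'}|<1$.

The convergence argument applies to $B=0$ and $B=\frac12$. Hence $(\Xi_{n'},\eta_{n'})$ converges, which proves (10). Multiplying all $\alpha_k$, $k\ge n$, by $e^{i\vartheta}$ changes $(\Xi,\eta)$ to $(\Xi,e^{i\vartheta}\eta)$. This gives the rotation invariance.

*Gaussianity.* For the circular model this is [CN, Proposition 3.1]. For the real model, take the Jacobi ensemble with $\nu$ pairs and put $p_k=2\sum_{i\le\nu}\cos k\theta_i$. Then $\log P_{2\nu}(z)=-\sum_kp_kz^k/k$, so the $p_k$ converge jointly in law. The angles in $(0,\pi)$ have density
$$\varrho\propto\prod_{i<j}|\cos\theta_i-\cos\theta_j|^\beta\prod_i\sin^{2a+1}(\theta_i/2)\cos^{2b+1}(\theta_i/2).$$
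Let $f=f(p_1,\dots,p_L)$ be smooth and compactly supported, and let $k\le L$. Integration by parts, with no boundary terms since $a,b>-1$, gives
$$E\Big[\sum_i\sin k\theta_i\,\partial_{\theta_i}f+f\sum_i\big(k\cos k\theta_i+\sin k\theta_i\,\partial_{\theta_i}\log\varrho\big)\Big]=0.$$
The first sum equals $-k\nu\,\partial_{p_k}f+O(\sum_{l\le2L}|p_l|)$. In the second sum, the interaction contributes $-\frac\beta2\sum_{i\ne j}K(\theta_i,\theta_j)$, where
$$K(\theta,\theta')=\frac{\sin k\theta\sin\theta-\sin k\theta'\sin\theta'}{\cos\theta-\cos\theta'},\qquad\frac1\pi\int_0^\pi K(\theta,\theta')\,d\theta'=-\cos k\theta.$$
The kernel $K$ is a symmetric polynomial of degree $k$ in $\cos\theta,\cos\theta'$. So $\sum_{i,j}K(\theta_i,\theta_j)=-\nu p_k+O(1)$ on the support of $f$. The diagonal terms, and all other terms of the second sum, are sums of polynomials in $\cos\theta_i$ of degree at most $k$. Hence, on the support of $f$, the second sum equals $\nu(\beta p_k/2-c_k)+O(1)$ for a deterministic constant $c_k$.

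Divide by $\nu$ and let $\nu\to\infty$. The variables $p_l/\nu$ are bounded and tend to zero in probability. The limit law therefore satisfies
$$E[(\beta p_k/2-c_k)f]=kE[\partial_{p_k}f].$$
These identities characterize independent Gaussians with variances $2k/\beta$. ∎

We henceforth take $G=\varphi_\infty-E\varphi_\infty$. A *bulk test function* is a continuous function with support in $\{s>0\}$.

**Proposition 7.** *If $\gamma<\sqrt2$ and $g$ is a bulk test function, then $\int gW_m\,d\theta\to M_\gamma(g)$ in $L^1$.*

*Proof.* Fix a large $m$ and $\theta\in\Theta_m$. Let $z=re^{i\theta}$ and $\widetilde W_r=e^{w\cdot\varphi_\infty(z)}/Ee^{w\cdot\varphi_\infty(z)}$. We show that
$$\limsup_{r\uparrow1}E|E_m\widetilde W_r-W_m|\lesssim m^{-1/3}.\tag{11}$$
These $L^1$ norms are bounded in $r$ and $\theta$. So (11) and (G1) give $E|E_mM_\gamma(g)-\int gW_m|\lesssim m^{-1/3}$. The proposition then follows from martingale convergence.

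Fix $\varepsilon>0$ and put $n=\lfloor\varepsilon/(1-r)\rfloor$. For $\rho\in[0,1]$ and a phase $u$ at time $n$, define
$$Y(z')=\frac{e^{w\cdot\varphi_n(z')}F_\rho(uB_n(z'))}{c_w(\theta)\,n^{\gamma^2/2}H(\rho)},\qquad|z'|\le1.$$
The estimates below are uniform in $\rho$ and $u$, and $o(1)$ refers to $r\uparrow1$.

The polynomial $\Phi_n^*(1-\rho uB_n)$ has no zeros in the open disc. So $\log Y(z)$ is the Poisson integral $\mathcal P_z[\log Y]$ of its boundary values. Let $A(\theta')=\max(1,EY(e^{i\theta'}))$. Jensen's inequality gives $Y(z)\le e^{\mathcal P_z[\log A]}\mathcal P_z[Y/A]$, and hence
$$EY(z)\le e^{\mathcal P_z[\log A]}\le1+o(1).$$
The last step uses Lemma 5, the continuity of $c_w$ at $\theta$, and the integrability of $\log s$. Lemma 5 also gives $EY(e^{i\theta})=1+o(1)$.

Next consider $(Y(e^{i\theta})-Y(z))_+$. By Lemma 4, the event $|1-\rho uB_n|<\delta$ contributes at most $C\|F_\rho\mathbf 1_{|1-\rho B|<\delta}\|_{p_0}$ to its mean. This tends to zero with $\delta$, uniformly in $\rho$. Off this event,
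$$(Y(e^{i\theta})-Y(z))_+\le C_\delta W_n\min(1,|\Delta_n|+D_n),$$
in the notation of Lemma 3 with $z'=z$. By that lemma the right side has mean at most $C_{\delta,\theta}\,\varepsilon^c$.

Together with the bounds on the two means, this gives
$$E|Y(z)-Y(e^{i\theta})|\le o_\varepsilon(1)+o(1),$$
where $o_\varepsilon(1)\to0$ as $\varepsilon\to0$. By Lemma 5 and (7),
$$E|E_mY(z)-W_m|+|EY(z)-1|\le Cm^{-1/3}+o_\varepsilon(1)+o(1).\tag{12}$$

Finally, use (10). Given $(\Xi,|\eta|)$, we can write $\eta=\rho u$ with $\rho=|\eta|$ and $u$ a phase at time $n$. Then $e^{w\cdot\varphi_\infty(z)}$ is a deterministic multiple of $e^{w\cdot\Xi}H(\rho)Y(z)$. Average (12) over the law of $(\Xi,\rho)$, weighted by $e^{w\cdot\Xi}H(\rho)$. The total weight is finite, because $\varphi_\infty(z)$ is Gaussian and $EY(z)\ge\frac12$. Letting $r\uparrow1$ and then $\varepsilon\downarrow0$ proves (11). ∎

## 5. Concentration

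Fix $w$ with $0<\gamma\le\sqrt2$. Let $K_j=\lfloor\exp(j^{1/100})\rfloor$, and consider only $j\ge j_*$, where $j_*$ is a large constant. Given $n$, let $J$ be the first index with $K_J\ge n$, and replace $K_J$ by $n$. Put
$$t_j=\log K_j,\qquad T=t_J=\log n,\qquad\delta_j=t_{j+1}-t_j\le d_j:=j^{-99/100}.$$
Then $t_j\asymp j^{1/100}$, and $\{s\ge1/(2j)\}\subset\Theta_{K_j}$. Write $E^j$ and $\operatorname{Var}^j$ for the conditional mean and variance given $\mathcal F_{K_j}$. Define
$$\zeta_j(\theta)=(X_j,X_j')=\gamma^{-1}\big(w\cdot\varphi_{K_j}-\log c_w(\theta),\ (iw)\cdot\varphi_{K_j}\big),\qquad\xi_j=\zeta_{j+1}-\zeta_j.$$

For $t\ge1$ and $\zeta=(x,x')\in\mathbb R^2$ put
$$e_{\gamma'}=e^{\gamma'x-\gamma'^2t/2},\qquad S=\sqrt2\,t-x,\qquad\ell(t)=t^{1/10},\qquad\mathcal L=\partial_t+\tfrac12\Delta_\zeta.$$
For any function $U$ of $(t,\zeta)$, write $U_j=U(t_j,\zeta_j(\theta))$. With $w'=\gamma'w/\gamma$,
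$$(e_\gamma)_j=W_{K_j},\qquad(e_{\gamma'})_j=c_{w'}\,c_w^{-\gamma'/\gamma}\,W^{w'}_{K_j}.\tag{13}$$

Choose $\varepsilon_0>0$ so that $\Gamma=[\gamma-2\varepsilon_0,\gamma+2\varepsilon_0]\subset(0,\infty)$ and $\operatorname{Re}w'>-1$ for all $\gamma'\in\Gamma$. If $\gamma<\sqrt2$, require also $\gamma+2\varepsilon_0<\sqrt2$.

Call a smooth function $U:[1,T]\times\mathbb R^2\to\mathbb C$ *admissible* if it and its derivatives up to order three are bounded by a constant times
$$\mathcal H=t^2(t+|x|)\int e_{\gamma'}\,\pi(d\gamma')$$
for some probability measure $\pi$ on $[\gamma-\varepsilon_0,\gamma+\varepsilon_0]$. In every application the constant is independent of $n$.

Considering $|x|\le Ct$ and $|x|>Ct$ separately gives
$$(t+|x|)e_{\gamma'}\lesssim te_{\gamma'}+e^{-t}(e_{\gamma'-\varepsilon_0}+e_{\gamma'+\varepsilon_0}).$$
Thus $\mathcal H\lesssim t^3\Omega$, where $\Omega$ is a probability mixture of the $e_{\gamma'}$, $\gamma'\in\Gamma$. By (7), (13) and Lemma 2, we also get
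$$E\mathcal H_j\lesssim t_j^3\tag{14}$$
in two situations: when $\theta$ lies in a fixed compact subset of $\{s>0\}$; and when $\pi$ is the point mass at $\gamma$ and $s\ge1/j$.

**Lemma 8.** *(i) If $U$ is admissible and $s\ge1/j$, then*
$$E^j[U_{j+1}-U_j]=\delta_j(\mathcal LU)_j+O(d_j^{3/2}\mathcal H_j),$$
$$E^j|U_{j+1}-U_j-(\nabla U)_j\cdot\xi_j|^2\lesssim d_j^2\mathcal H_j^2.$$
*(ii) If $f(\theta)\in\mathbb C^2$ is $\mathcal F_{K_j}$-measurable, then*
$$\operatorname{Var}^j\int f\cdot\xi_j\,d\theta\lesssim K_j^{-1}\|f\|_2^2+d_j^2\|f\|_1^2.$$

*Proof.* (i) Lemma 1 gives $E^je^{\lambda\cdot\xi_j}=e^{\delta_j\lambda\cdot\lambda/2}+O(K_j^{-1/3})$ for $\lambda$ in any fixed ball of $\mathbb C^2$. By Cauchy's estimates this may be differentiated in $\lambda$. The error $K_j^{-1/3}$ is smaller than any power of $d_j$. So $\xi_j$ has conditional mean $O(d_j^2)$ and second moment matrix $\delta_j\mathrm{Id}+O(d_j^2)$, and
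$$E^j[|\xi_j|^re^{C|\xi_j|}]\lesssim d_j^{r/2}\qquad(0\le r\le4).$$
Both claims follow from Taylor's formula.

(ii) Put $K=K_j$ and $\tilde\alpha_k=\alpha_k-E\alpha_k$. Norms of random variables here are conditional $L^2$ norms. By (4), $\log(1-\alpha_kB_k)+\tilde\alpha_kB_k$ has norm $O(1/k)$. Hence $\varphi_k-\varphi_K$ has norm $O(d_j^{1/2})$ for $K\le k\le K_{j+1}$. By (2), so does $B_k-B_Ke^{i(k-K)\theta}$. Orthogonality of martingale differences then gives
$$\varphi_{K_{j+1}}-\varphi_K=-B_K\sum_{k=K}^{K_{j+1}-1}\tilde\alpha_ke^{i(k-K)\theta}+\mathcal E(\theta),$$
where $\mathcal E(\theta)$ has norm $O(d_j)$ uniformly in $\theta$.

By Minkowski's inequality, $\mathcal E$ contributes $O(d_j^2\|f\|_1^2)$ to the variance. The main term, integrated against $f$, has the form $\sum_k(\tilde\alpha_kf_k+\overline{\tilde\alpha_k}f_k')$. Here $(f_k)$ and $(f_k')$ are Fourier coefficients, at distinct frequencies, of two $\mathcal F_K$-measurable functions bounded by $C|f|$. By independence and Bessel's inequality, its variance is $O(K^{-1}\|f\|_2^2)$. ∎

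Write $\|Z\|_0=E\min(1,|Z|)$. This metrizes convergence in probability.

**Proposition 9.** *Let $g$ be a deterministic measurable function with $|g|\le2$, supported in a compact set $I\subset\{s>0\}$. Let $U$ be admissible and vanish where $S\le\ell(t)$. Put $N_j=\int gU_j\,d\theta$. Then, for large $m<J$,*
$$\Big\|N_J-N_m-\sum_{j=m}^{J-1}\delta_j\int g\,(\mathcal LU)_j\,d\theta\Big\|_0\le\epsilon(m).$$
*Here $\epsilon(m)\to0$ as $m\to\infty$, and $\epsilon(m)$ depends on $g$, $U$ and $n$ only through $I$ and the admissibility constant.*

*Proof.* By Lemma 8(i) and (14), the displayed sum differs from $\sum_jE^j[N_{j+1}-N_j]$ by $O(\sum_{j\ge m}d_j^{3/2}t_j^3)$ in $L^1$. This tends to zero. It remains to bound the martingale part of $N_J-N_m$.

Lemma 8 and Minkowski's inequality give
$$\operatorname{Var}^jN_{j+1}\lesssim e^{-t_j}\int_I\mathcal H_j^2\mathbf 1_{S_j\ge\ell(t_j)}\,d\theta+d_j^2\Big(\int_I\mathcal H_j\,d\theta\Big)^2.$$
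For $S\ge\ell(t)$ and $\gamma'\in\Gamma$,
$$e^{-t}e_{\gamma'}=e^{-\gamma'S-(\sqrt2-\gamma')^2t/2}\le e^{-c\ell(t)}.$$
Hence, with $Z_j=\int_I\Omega_j\,d\theta$,
$$\operatorname{Var}^jN_{j+1}\lesssim t_j^6\big(e^{-c\ell(t_j)}Z_j+d_j^2Z_j^2\big).$$

By (7) and (13), $Z_j\le2E^jZ_J$ and $EZ_J\lesssim1$. Doob's inequality gives $P(\max_{m\le j\le J}Z_j>A)\lesssim1/A$. Stop the martingale at the first $j$ with $Z_j>A$. For $A\ge1$, its variance is at most
$$CA^2\sum_{j\ge m}t_j^6\big(e^{-c\ell(t_j)}+d_j^2\big),$$
which is the tail of a convergent series. Let $m\to\infty$ and then $A\to\infty$. ∎

Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$\widehat U=U\,\chi(S/\ell(t)).$$
If $U$ is admissible, then $\widehat U$ satisfies the hypotheses of Proposition 9. If also $\mathcal LU=0$, then
$$|\mathcal L\widehat U|\lesssim\ell(t)^{-1}(|U|+|\nabla U|)\,\mathbf 1_{\ell(t)\le S\le2\ell(t)}.\tag{15}$$

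Let $q\ne0$ be an integer. By (2), $B_n^q$ equals $e^{iv\cdot\zeta_J}$ times a deterministic unimodular function of $\theta$, where $v=(v_1,v_2)\in\mathbb R^2$ is fixed and $|v|=2|q|/\sqrt\beta$. The function
$$U^{(q)}=e_\gamma\,e^{iv\cdot\zeta}\exp\big(-(\tfrac12|v|^2-i\gamma v_1)(T-t)\big)$$
is admissible and solves $\mathcal LU^{(q)}=0$. Up to that unimodular factor, $U^{(q)}_J=W_nB_n^q$.

**Corollary 10.** *If $\gamma<\sqrt2$, $q\ne0$ and $g$ is a bulk test function, then $\int gW_nB_n^q\,d\theta\to0$ in probability.*

*Proof.* Apply Proposition 9 to $\widehat U^{(q)}$, absorbing the unimodular factor into $g$. Both $|\mathcal L\widehat U^{(q)}|$ and $|U^{(q)}-\widehat U^{(q)}|$ are bounded by
$$Ce_\gamma\mathbf 1_{S\le2\ell(t)}\lesssim e^{-ct}e_{\gamma+\varepsilon_0}.$$
So the drift sum is $O(e^{-ct_m})$ in $L^1$, and the cutoff at time $T$ is negligible. For fixed $m$, $N_m\to0$ as $n\to\infty$. Now let $m\to\infty$. ∎

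## 6. The critical case

In this section $\gamma=\sqrt2$, so $e_\gamma=e^{t-\sqrt2S}$. For any smooth $f$,
$$\mathcal L\big(e_\gamma f(t,S)\big)=e_\gamma\,(\partial_t+\tfrac12\partial_S^2)f.$$

For $A\ge1$ define
$$\mathcal A_n=\Big\{\int_{\Theta_k}W_k\,d\theta\le A\ \text{ for all }k_1\le k\le n\Big\},\qquad\mathcal A=\bigcap_n\mathcal A_n.$$
By (7), $\int_{\Theta_k}W_k\le2E_k\int_{\Theta_n}W_n$. Doob's inequality gives $P(\mathcal A^c)\lesssim1/A$.

Put
$$R(t)=\sqrt{\frac T{T+1-t}},\qquad U^*=\sqrt T\,e_\gamma\operatorname{erf}\Big(\frac S{\sqrt{2(T+1-t)}}\Big).$$
On $[1,T]$ we have $1\le R(t)\le\sqrt t$. The function $U^*$ solves $\mathcal LU^*=0$. It and its derivatives are $O(R(t)(1+|S|)e_\gamma)$, so it is admissible. Splitting the sum at $t=T/2$ gives
$$\sum_{j=m}^{J-1}\delta_jR(t_j)\,t_j^{-6/5}\lesssim t_m^{-1/5}.\tag{16}$$

**Lemma 11.** *If $s\ge1/J$, then*
$$E[W_n;\ S_J\le2\ell(T),\ \mathcal A_n]\lesssim_As^{-1/2}T^{-6/5},\tag{17}$$
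$$\sqrt T\,E[W_n;\mathcal A_n]\lesssim_As^{-1/2}.\tag{18}$$

*Proof. Step 1: a lower barrier.* We show that for $j\le J$, $k=K_j$ and $s\ge1/j$,
$$E[W_k;\ S_j\le-\ell(t_j),\ \mathcal A_k]\lesssim_Aj^{-2}.\tag{19}$$
Let $\ell=\ell(t_j)\asymp j^{1/1000}$ and $h=e^{-\ell}/k$. On the event in (19), $W_k(\theta)\ge ke^{\sqrt2\ell}$.

Suppose that $|\varphi_k(e^{i\theta'})-\varphi_k(e^{i\theta})|\le1$ for at least half of the points $\theta'\in[\theta,\theta+h]$. Then Lemma 2 gives
$$\int_{\Theta_k}W_k\,d\theta'\gtrsim j^{-C}e^{(\sqrt2-1)\ell}.$$
For large $j$ this contradicts $\mathcal A_k$. So the indicator in (19) is at most
$$\frac2h\int_\theta^{\theta+h}\mathbf 1\{|\varphi_k(e^{i\theta'})-\varphi_k(e^{i\theta})|>1\}\,d\theta'.$$
By Lemma 3, the left side of (19) is $O(j^Ce^{-c\ell})$. This proves (19).

*Step 2: a general inequality.* Let $j_0=\max(j_*,\lceil1/s\rceil)$, so that $t_{j_0}^3\lesssim s^{-1/2}$. Let $U\ge0$ be admissible, with $\pi$ the point mass at $\gamma$. The events $\mathcal A_{K_j}$ are adapted and decreasing. Hence Lemma 8(i) and (14) give
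$$E[U_J;\mathcal A_n]\lesssim s^{-1/2}+\sum_{j=j_0}^{J-1}\delta_jE\big[|(\mathcal LU)_j|;\mathcal A_{K_j}\big].\tag{20}$$

*Step 3: proof of (17).* Put $L=\ell(T)$, $y=S+3L$ and $\sigma=T-t+L^2$. Take
$$U=\frac{T^{3/2}}L\,e_\gamma\,\frac y{\sigma^{3/2}}\,e^{-y^2/(2\sigma)}\chi(y).$$
This function is nonnegative. It is admissible because $T/\sigma\le t$ and $(1+|y|)/L\lesssim1+|S|$.

Without the factor $\chi(y)$ it solves $\mathcal LU=0$. So $\mathcal LU$ is supported in $1\le y\le2$. There $S\le-\ell(t)$ and $|\mathcal LU|\lesssim t^{3/2}e_\gamma$. By (19) and (20), $E[U_J;\mathcal A_n]\lesssim_As^{-1/2}$.

At $t=T$ we have $U\gtrsim T^{3/2}L^{-3}e_\gamma=T^{6/5}e_\gamma$ for $-L\le S\le2L$. Together with (19) for $j=J$, this proves (17).

*Step 4: proof of (18).* Apply (20) to $\widehat U^*\ge0$. By (15),
$$|\mathcal L\widehat U^*|\lesssim R(t)\,e_\gamma\mathbf 1_{S\le2\ell(t)}.\tag{21}$$
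Using (17) at each time $K_j$, and then (16), we get $E[\widehat U_J^*;\mathcal A_n]\lesssim_As^{-1/2}$. Finally,
$$|\widehat U^*_J-\sqrt T\,W_n|\lesssim\sqrt T\,W_n\big(\mathbf 1_{S_J\le2L}+e^{-L^2}\big).\tag{22}$$
Together with (17), this gives (18). ∎

**Proposition 12.** *For every bulk test function $g$ and every integer $q\ne0$, in probability,*
$$\sqrt T\int gW_n\,d\theta\to\sqrt{2/\pi}\,M'(g),\qquad\sqrt T\int gW_nB_n^q\,d\theta\to0.$$

*Proof.* We may assume $|g|\le1$. Suppose that $U$ is admissible and that $|\mathcal L\widehat U|$ satisfies the bound in (21). By (16) and (17), the drift sum in Proposition 9 has $L^1$ norm $O_A(t_m^{-1/5})$ on $\mathcal A$. Since $P(\mathcal A^c)\lesssim1/A$, we obtain
$$\Big\|\int g\widehat U_J\,d\theta-\int g\widehat U_m\,d\theta\Big\|_0\le\epsilon'(m),\qquad\epsilon'(m)\to0.\tag{23}$$
This is uniform in $n$. It is also uniform over deterministic test functions bounded by $2$ with the same support. We apply (23) to three functions. Put
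$$\mathcal D_m=\int g\,S_m\,\chi(S_m/\ell(t_m))\,W_{K_m}\,d\theta.$$

*First, $U=\sqrt T\,U^{(q)}$.* Since $\sqrt Te^{-|v|^2(T-t)/2}\lesssim R(t)$, this function is admissible, and (15) gives the bound in (21). For fixed $m$, $\int g\widehat U_m\to0$ as $n\to\infty$. By (17), the cutoff at time $T$ is negligible. This proves the second limit.

*Second, $U=U^*$.* For fixed $m$, $\int g\widehat U_m^*\to\sqrt{2/\pi}\,\mathcal D_m$ as $n\to\infty$. By (17), (22) and (23),
$$\limsup_{n\to\infty}\Big\|\sqrt T\int gW_n\,d\theta-\sqrt{2/\pi}\,\mathcal D_m\Big\|_0\le\epsilon'(m).\tag{24}$$

*Third,* for $0<\lambda<\varepsilon_0$ take
$$U=\frac{e_{\gamma-\lambda}-e_{\gamma+\lambda}}\lambda=\frac1\lambda\int_{\gamma-\lambda}^{\gamma+\lambda}(\gamma't-x)\,e_{\gamma'}\,d\gamma'=\frac{2\sinh\lambda S}\lambda\,e^{-\lambda^2t/2}e_\gamma.$$
The first expression shows that $\mathcal LU=0$. The second shows that $U$ is admissible, uniformly in $\lambda$. For $0\le S\le2\ell(t)$ we have $\lambda S-\lambda^2t/2\le S^2/(2t)\le2$. So the third expression gives $|U|+|\nabla U|\lesssim\ell(t)e_\gamma$ there. By (15), the estimate (23) holds uniformly in $\lambda$.

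Let $\gamma'=\gamma-\lambda$, and use the test function $g_\lambda=g\,c_w^{\gamma'/\gamma}/c_{w'}$. By Lemma 2, $g_\lambda\to g$ uniformly as $\lambda\to0$. For fixed $\lambda$,
$$|\lambda\widehat U_J-(e_{\gamma'})_J|\le2e^{2\lambda\ell(T)-\lambda^2T/2}\,W_n.$$
So (13) and Proposition 7 give $\int g_\lambda\widehat U_J\to\lambda^{-1}M_{\sqrt2-\lambda}(g)$ as $n\to\infty$.

Now let $\lambda\to0$. The last expression tends to $2M'(g)$ by (G2), while $\int g_\lambda\widehat U_m\to2\mathcal D_m$. Hence (23) yields
$$\|2M'(g)-2\mathcal D_m\|_0\le\epsilon'(m).$$
Combine this with (24) and let $m\to\infty$. ∎

## 7. Proof of the Theorem

If $\gamma<\sqrt2$, put $\Lambda_n=1$ and $M=M_\gamma$, and let $\mathcal A$ and $\mathcal A_n$ be the whole probability space. If $\gamma=\sqrt2$, put $\Lambda_n=\sqrt{\log n}$ and $M=\sqrt{2/\pi}\,M'$.

In the coupling (3),
$$\mu_{n+1}(d\theta)=\frac{W_nF_1(uB_n)}{E[W_nF_1(uB_n)]}\,d\theta.$$
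By Lemma 5, the denominator tends to $H(1)$ uniformly on $\{s\ge1/\log n\}$. On the same set, for every $F\in L^{p_0}$,
$$\Lambda_nE\big[W_n|F(uB_n)|;\mathcal A\big]\lesssim_As^{-1/2}\|F\|_{p_0}.\tag{25}$$
To see this, enlarge $\mathcal A$ to $\mathcal A_{\lfloor n/2\rfloor}$ and apply Lemma 4. Then use (7) in the subcritical case and (18) in the critical case.

**Away from $\pm1$.** Let $g$ be a bulk test function. Let $F$ be a trigonometric polynomial with mean $H(1)$. Propositions 7 and 12 and Corollary 10 give
$$\Lambda_n\int gW_nF(uB_n)\,d\theta\to H(1)M(g)$$
in probability. Such polynomials approximate $F_1$ in $L^{p_0}$. Applying (25) to $F_1-F$, and then letting $A\to\infty$, we obtain $\Lambda_n\mu_{n+1}(g)\to M(g)$ in probability.

**Near $\pm1$.** The mean of $\mu_{n+1}$ is Lebesgue measure. Therefore
$$\Lambda_nE\mu_{n+1}\{s<1/\log n\}\lesssim(\log n)^{-1/2}.$$
Together with (25), this gives, for $0<\varepsilon\le1$,
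$$\limsup_{n\to\infty}E\big[\Lambda_n\mu_{n+1}\{s\le\varepsilon\};\mathcal A\big]\lesssim_A\int_{s\le\varepsilon}s^{-1/2}d\theta\lesssim_A\sqrt\varepsilon.$$
By Fatou's lemma and the convergence away from $\pm1$, also $E[M\{s<\varepsilon\};\mathcal A]\lesssim_A\sqrt\varepsilon$.

Since $P(\mathcal A^c)\lesssim1/A$, the measure $M$ is finite almost surely, and the mass near $\pm1$ is negligible in probability. Thus $\Lambda_n\mu_{n+1}(g)\to M(g)$ in probability for every continuous function $g$ on the circle. The space of such functions is separable, so this is weak convergence in probability. ∎
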